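# Uniform spectral gaps for two-parameter Ruelle operators on arbitrary hyperbolic flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Petkov and Stoyanov state a two-parameter spectral estimate, and a large deviation theorem for exponentially small windows, under three geometric assumptions on the flow. We remove all three. On every non-trivial hyperbolic basic set, almost every observable, in any regularity class up to that of the flow, satisfies such an estimate for all Hölder potentials at once. We also show that the original statements fail for some observables, so an exceptional set is unavoidable. As applications we obtain sharp large deviations without constancy along stable leaves, and the $C^\infty$-density of exponential mixing among Axiom A flows.

## 1. Results

### 1.1 Setting

Let $\varphi_t$ be the flow of a $C^r$ vector field $X$ on a smooth Riemannian manifold $M$, with $r\in\{1,2,\dots,\infty\}$. Let $\Lambda$ be a hyperbolic basic set that is not a single orbit. Fix a Markov coding. We use only the following standard properties [B, BR].

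- There are a mixing two-sided subshift of finite type $(\Sigma,\sigma)$ and Hölder maps $\tau:\Sigma\to(0,\infty)$ and $\pi:\Sigma\to\Lambda$ with $\varphi_{\tau(x)}\pi x=\pi\sigma x$.
- The map $\Pi(x,t)=\varphi_t\pi x$ sends the suspension $\Sigma^\tau$ onto $\Lambda$ and is bounded-to-one. The points that are alone in their fibre are dense.
- Put $g_G(x)=\int_0^{\tau(x)}G(\Pi(x,t))\,dt$. If $F$ is Hölder with flow pressure $\Pr_\varphi(F)=0$, then $f=g_F$ has $\Pr(f)=0$. The equilibrium state $m_F$ is the normalized image of $\mu_f\times dt$, where $\mu_f$ is the Gibbs measure of $f$.

Write $S_n\psi=\sum_{j=0}^{n-1}\psi\circ\sigma^j$. Let $|\psi|_\theta$ be the least constant such that $|\psi(x)-\psi(y)|\le|\psi|_\theta\theta^k$ whenever $x_j=y_j$ for $|j|<k$. Put
$$\|h\|_{\theta,R}=\|h\|_\infty+|h|_\theta/R,\qquad \|h\|_\theta=\|h\|_{\theta,1}.$$
Let $\mathcal F_\theta$ be the space of functions of $(x_j)_{j\ge0}$ with finite norm.

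Sinai's lemma [PP] gives $\psi=\psi^++U\psi-U\psi\circ\sigma$. Here $\psi^+$ and $U\psi$ are Hölder and linear in $\psi$, and $\psi^+$ depends only on $(x_j)_{j\ge 0}$. If $\psi$ already has this property, then $\psi^+=\psi$. On the one-sided shift set
$$L_\psi h(x)=\sum_{\sigma y=x}e^{\psi^+(y)}h(y).$$

Let $\mathcal C$ be the space of real $C^s$ functions on a compact smooth neighbourhood of $\Lambda$, where $0<s\le r$. A Borel set $\mathcal G\subset\mathcal C^d$ is *prevalent* if some random element $\Gamma$ with compactly supported law satisfies $G_0+\Gamma\in\mathcal G$ almost surely, for **every** $G_0$. This is the standard meaning of "almost every" in function spaces. Prevalent sets are dense, and countable intersections of them are prevalent [HSY].

### 1.2 Previous results

References are from memory; I could not search the literature.

The source [PS] assumes Lipschitz holonomies, local non-integrability and regular distortion. Its Theorem 1 asserts estimate (1) below for every Hölder $g$ in the cone $|w|\le B|b|$, extending the range $|w|\le B|b|^\nu$ of [PS16]. Its Theorem 2 deduces sharp large deviations when $G$ is also constant on the stable leaves of the flow boxes. The sequel [PS20] treats continuous time in the same setting and builds on that Theorem 1.

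Even with one parameter, the uniform gaps I know for smooth systems require special geometry:

- regular foliations or holonomies (Dolgopyat [D1], Naud [N], Stoyanov [S1], Butterley–War [BW]);
- a contact structure (Stoyanov [S2]);
- dimension three (Tsujii–Zhang [TZ]).

For general basic sets and typical smooth data, the best results I know give superpolynomial mixing (Dolgopyat [D2], Field–Melbourne–Török [FMT]) and sharp asymptotics in polynomially small windows (Pollicott–Sharp [PoS]). Dolgopyat [D3] obtains exponential mixing for generic symbolic Hölder roofs, but those perturbations are not smooth on $M$.

### 1.3 New results

**Theorem A.** For each $d\ge1$ there is a prevalent set $\mathcal G_d\subset\mathcal C^d$ with the following property. Let $G\in\mathcal G_d$ and $g=g_G$. Let $f$ be any real Hölder function on $\Sigma$, let $f^+,\tau^+,g^+\in\mathcal F_\theta$, and let $A\ge1$ and $\varepsilon>0$. Then there are $C,R_0,a_0>0$ and $\rho<1$ such that, with $R=1+|b|+|w|$,
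$$\big\|L^n_{f-(a+ib)\tau+(c+iw)\cdot g}\big\|_{\theta,R}\le C\,e^{n\Pr(f)}\rho^nR^{\varepsilon}\tag{1}$$
whenever $n\ge1$, $|a|,|c|\le a_0$, $R\ge R_0$ and $|b|\le|w|^A$.

No geometric assumption is made on the flow, and it need not be weak mixing. The range includes all large frequencies outside the cone of [PS].

**Theorem B.** Let $G\in\mathcal G_1$. Let $F$ be Hölder with $\Pr_\varphi(F)=0$, and put $f=g_F$. Let $a$ be any interior point of the set of averages of $G$ over invariant probability measures on $\Lambda$. There is $\delta>0$ such that the following hold uniformly over intervals $I\subset[-1,1]$.

(i) Let $J$ be the minimum of $t\mapsto\Pr(f+t(g-a\tau))$, attained at $\xi$, and let $\omega$ be the second derivative there. There is $K>0$ such that, for $|I|\ge e^{-\delta n}$,
$$\mu_f\{S_n(g-a\tau)\in I\}=\frac{Ke^{nJ}}{\sqrt{2\pi\omega n}}\Big(1+O\big(\tfrac1n\big)\Big)\int_Ie^{-\xi y}dy .$$

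(ii) Let $\gamma$ be the minimum of $t\mapsto\Pr_\varphi(F+t(G-a))$, attained at $\xi'$. Put $Y_T=\int_0^T(G-a)\circ\varphi_t\,dt$. There are numbers $K_T$, independent of $I$, such that, for $|I|\ge e^{-\delta T}$,
$$m_F\{Y_T\in I\}=e^{\gamma T}\big(K_T+O(T^{-2/3})\big)\int_Ie^{-\xi'y}dy .$$

Constancy on stable leaves, which Remark 3 of [PS] describes as difficult to remove, is not assumed. Part (ii) transfers the classical fixed-window asymptotic $K_T\sim K'/\sqrt T$ to exponentially small windows; see the remark after its proof.

**Theorem C.** Let $s\ge1$ and let $H\in\mathcal G_1$ be positive. Then the flow of $X/H$ on $\Lambda$ mixes Hölder observables exponentially, for every Hölder equilibrium state.

Consequently, for $1\le r\le\infty$, a $C^r$-dense set of Axiom A vector fields on a compact manifold has this property on all non-trivial basic sets.

**Scope.** I do not prove that these sets are open. For a fixed flow, Theorem A omits the cusp $|w|<|b|^{1/A}$. Some omission is necessary, since (1) fails at $w=0$ when $\tau$ is constant.

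After a typical time change nothing is omitted. If $(H,G)\in\mathcal G_2$ and $H>0$, the flow of $X/H$ has roof $g_H$, and the observable $G/H$ induces $g_G$. Theorem A with $d=2$ and $b=0$ then gives the two-parameter estimate for this pair at **all** large frequencies.

**Method and credit.** We reduce (1) to power decay of an oscillatory sum over quadrilaterals, in the spirit of fractal uncertainty principles. The passage from an integral bound to a norm bound is Dolgopyat's [D1]. We estimate the sum by Kahane's high-moment method [K]. The main new step is to isolate one pair of orbit arcs by counting repeated words, much as in Lempel–Ziv coding. This works at spatial scale $e^{-C\sqrt{\log R}}$, which is coarse enough to allow $C^\infty$ perturbations.

## 2. An exceptional set is unavoidable

We use the standard transitivity criterion for circle extensions. If $G$ is not flow independent in the sense of [PS], then for some $(\alpha,\beta)\ne(0,0)$ all periodic sums of $\alpha\tau+\beta g$ are integers. By Livšic's theorem, $e^{2\pi i(\alpha\tau+\beta g)}$ is then a Hölder coboundary.

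**Proposition 1.** Theorems 1 and 2 of [PS] are false as stated.

*Proof.* In Theorem 1 take $g=\tau$, $B=1$, $w=b$ and $a=c=0$. The operator is $L_f$, whose spectral radius is $e^{\Pr(f)}$. This contradicts the asserted bound.

For Theorem 2, take the geodesic flow of a Schottky surface on its non-wandering set. It satisfies the standing assumptions [S1], and the coding can be chosen so that $\Pi$ is a homeomorphism.

The transition graph has two simple cycles of different lengths, so their symbol counts are not proportional. Choose real algebraic numbers $v_i$, linearly independent over $\mathbb Q$, whose sums over these two cycles have opposite signs. Let $\chi_0$ be a smooth bump of integral $1$ supported in $(0,\min\tau)$. Set
$$G(\Pi(x,t))=a+v_{x_0}\chi_0(t),\qquad 0\le t\le\tau(x),$$
with $a$ so large that $G>0$. Then $G$ is Hölder and constant on the stable leaves of the boxes. The level $a$ is interior, and $g-a\tau=v$, where $v(x)=v_{x_0}$.

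To check flow independence, suppose $\alpha\tau+\beta v$ has integer periodic sums. Then $L_{2\pi iN\alpha\tau}$ is conjugate to $L_{-2\pi iN\beta v}$. By Dirichlet's theorem, the latter tends to $L_0$ along a sequence of integers $N\to\infty$. The one-parameter uniform gap [N, S1] forces $\alpha=0$. The two cycle sums have irrational ratio, so $\beta=0$ too.

Finally, $S_nv$ is a non-trivial integer combination of the $v_i$ with coefficients at most $n$. Liouville's inequality gives $|S_nv|\ge cn^{-C}$. Hence $\{|S_n(g-a\tau)|<e^{-\delta n}\}$ is empty for every $\delta>0$ and all large $n$. This contradicts (1.5) of [PS]. ∎

Nothing below uses the results of [PS], [PS16] or [PS20].

## 3. A criterion for the spectral estimate

For real Hölder $f$, let $h_f>0$ be the leading eigenfunction of $L_f$, and put
$$\tilde f=f^++\log h_f-\log h_f\circ\sigma-\Pr(f).$$
For $\psi=w\cdot g-b\tau$ write $\mathcal L_\psi=L_{\tilde f+i\psi}$. Then $\mathcal L_01=1$ and $L_{f+i\psi}^n=e^{n\Pr(f)}h_f\mathcal L_\psi^nh_f^{-1}$.

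The following facts are standard [PP]. The constants, including $\eta<1$, are locally uniform as $f$ varies in a finite-dimensional space.
$$\|\mathcal L_\psi^nh\|_\infty\le\|h\|_\infty,\qquad|\mathcal L^n_\psi h|_\theta\le\theta^n|h|_\theta+C_0R\|h\|_\infty,\tag{2}$$
$$\Big\|\mathcal L_0^nh-\int h\,d\mu_f\Big\|_\infty\le C\eta^n\|h\|_\theta,\tag{3}$$
$$\mu_f[x_0\dots x_{n-1}]\asymp e^{S_nf(x)-n\Pr(f)}\asymp e^{S_n\tilde f(x)}.\tag{4}$$

Let $u,v$ be admissible words of length $2n$, indexed by $[-2n,0)$ and $[0,2n)$ respectively. If $uv$ is admissible, fix $x_{uv}\in\Sigma$ extending it and set
$$\mathsf K(u,v)=\exp\Big(i\sum_{j=-n}^{n-1}\psi(\sigma^jx_{uv})\Big).$$
Otherwise set $\mathsf K(u,v)=0$. For independent words distributed according to a Gibbs measure $\nu$, define
$$Q_n^\nu(\psi)=\mathbb E_{u,u'}\big|\mathbb E_v\,\mathsf K(u,v)\overline{\mathsf K(u',v)}\big|^2 .$$
Two applications of Cauchy–Schwarz give, for all functions $\alpha,\beta$,
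$$|\mathbb E_{u,v}\,\mathsf K(u,v)\alpha(u)\beta(v)|\le Q_n^\nu(\psi)^{1/4}\|\alpha\|_\infty\|\beta\|_\infty.\tag{5}$$

Let $\mathcal N_j$ be the set of real Hölder $f$ such that $\mu_f[ue]\ge\mu_f[u]/j$ for every admissible one-symbol extension $ue$ of a possibly empty word $u$. By (4), every $f$ lies in some $\mathcal N_j$. Fix a countable subset $\mathcal N_j'$ that is dense in $\mathcal N_j$ for the supremum norm.

**Definition.** We say $G\in\mathcal G_d$ if, for all integers $A,j\ge1$, there is a rational $\kappa\in(0,1)$ with the following property. For every $f'\in\mathcal N_j'$, every integer $D\ge1$ and all sufficiently large integers $k$,
$$Q_{Dk}^{\mu_{f'}}(w\cdot g-b\tau)\le e^{-\kappa k}\quad\text{whenever } e^k\le R\le e^{k+1},\ |b|\le|w|^A.\tag{6}$$

This set is Borel, because $Q$ is continuous in $G$.

**Proposition 2.** If $G\in\mathcal G_d$, then (1) holds. In the same range, the operators normalized with respect to $f_1=f-a\tau+c\cdot g$ satisfy
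$$\|\mathcal L_\psi^n\|_{\theta,R}\le CR^\varepsilon\rho^n.\tag{7}$$

*Proof.* We may take $A$ to be an integer. Choose $j$ with $f\in\mathcal N_j$, and take the corresponding $\kappa$. Choose $\theta_1\in[\theta,1)$ such that $\tau,g,U\tau,Ug$ have finite $\theta_1$-seminorms, and then $D$ with $\theta_1^D\le e^{-2}$.

Put $\delta=\kappa/(128D)$. Choose $f'\in\mathcal N_j'$ and $a_0$ so that $\|f_1-f'\|_\infty\le\delta$ for $|a|,|c|\le a_0$. Write $\mu=\mu_{f_1}$, $\nu=\mu_{f'}$, $k=\lfloor\log R\rfloor$ and $n=Dk$. Then $R\theta_1^n=O(e^{-k})$. By (4), words of length $2n$ satisfy
$$\mu[u]\le Ce^{4n\delta}\nu[u].\tag{8}$$

*Step 1: an $L^1$ bound.* Let $\|h\|_{\theta,R}\le1$. For each word $v$ fix a one-sided sequence $y_v$ beginning with $v$. By (2),
$$\int|\mathcal L_\psi^{2n}h|\,d\mu=\sum_v\mu[v]\Big|\sum_ue^{S_{2n}\tilde f_1(uy_v)}e^{iS_{2n}\psi^+(uy_v)}h(uy_v)\Big|+O(e^{-k}),$$
where $u,v$ have length $2n$ and $uv$ is admissible. The positive weights in the inner sum add up to $1$. We separate the variables in each of its three factors.

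First, $h(uy_v)=h(y_u)+O(e^{-k})$.

Second, for every $x$ extending $uv$,
$$\sum_{t=-2n}^{-1}\psi^+(\sigma^tx)=\sum_{t=-n}^{n-1}\psi(\sigma^tx)+\Big[\sum_{t=-2n}^{-n-1}\psi^+(\sigma^tx)-U\psi(\sigma^{-n}x)\Big]+\big[U\psi(\sigma^nx)-S_n\psi^+(x)\big].$$
Up to $O(R\theta_1^n)$, the first sum on the right is the phase of $\mathsf K(u,v)$, the first bracket depends only on $u$, and the second depends only on $v$.

Third, let $q$ be the number of symbols and put $l=\lfloor\kappa k/(16\log q)\rfloor$. If $v_*$ is the prefix of $v$ of length $l$, then
$$e^{S_{2n}\tilde f_1(uy_v)}=e^{S_{2n}\tilde f_1(uy_{v_*})}(1+O(\theta^l)).$$

After these replacements, the terms with a given prefix $v_*$ form a sum of type (5). The absolute values are absorbed into $\beta$ as unimodular factors. By (4) and (8), $|\alpha|,|\beta|\le Ce^{4n\delta}$. Hence, for some $\kappa_1>0$,
$$\int|\mathcal L_\psi^{2n}h|\,d\mu\le C\big(q^le^{8n\delta}e^{-\kappa k/4}+\theta^l+e^{-k}\big)\le Ce^{-\kappa_1k}.$$

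*Step 2: the norm bound.* Applying (3) to $|\mathcal L_\psi^{2n}h|$ gives
$$\|\mathcal L_\psi^{2n+N}h\|_\infty\le C(e^{-\kappa_1k}+R\eta^N).$$
Then (2) gives
$$\|\mathcal L_\psi^{2n+2N}h\|_{\theta,R}\le C(e^{-\kappa_1k}+R\eta^N+\theta^N).$$
Take $N$ to be a large multiple of $k$. We obtain $D'$ and $\kappa_2\in(0,\varepsilon]$ with $\|\mathcal L_\psi^{D'k}\|_{\theta,R}\le e^{-\kappa_2k}$ for large $k$.

All powers of $\mathcal L_\psi$ are uniformly bounded by (2). Division with remainder therefore gives, for every $t\ge1$,
$$\|\mathcal L_\psi^t\|_{\theta,R}\le CR^\varepsilon e^{-\kappa_2t/D'}.$$
This is (7). To obtain (1), undo the normalization and shrink $a_0$ so that $\Pr(f_1)\le\Pr(f)+\kappa_2/(2D')$. ∎

## 4. The set $\mathcal G_d$ is prevalent

Cover $\Lambda$ by finitely many $C^r$ flow-box charts $z$, each extending to a slightly larger domain, in which $X$ is the last coordinate vector field. Fix $t_0\in(0,\frac12\min\tau]$ so small that each $P\in\Lambda$ lies in a chart whose image contains the cube of half-side $2t_0$ about $z(P)$.

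### 4.1 Reading symbols from positions

The coding need not be injective. The following lemma compensates for this.

**Lemma 3.** There are a word $W$ of odd length and $C_1>0$ with the following property. Suppose $x\in\Sigma$ contains copies of $W$ centred at $k_-<0<k_+$, with $|k_\pm|\le k$. If $0\le t<\tau(y)$ and
$$\operatorname{dist}(\Pi(y,t),\Pi(x,t_0))<e^{-C_1k},$$
then $|t-t_0|<t_0/2$ and $y=x$ on $[k_-,k_+]$.

*Proof.* Being alone in one's fibre is a flow-invariant property. So the set $\Sigma_0$ of $x$ for which every $(x,t)$ has this property is dense. Fix $x^*\in\Sigma_0$.

Let $L$ be large. Below, $o(1)$ tends to zero as $L\to\infty$, uniformly in everything else. By compactness there is $\varepsilon_0\in(0,1/L)$ such that, for $0\le t<\tau(y)$,
$$\operatorname{dist}(\Pi(y,t),\Pi(x^*,t_0))<2\varepsilon_0\ \Longrightarrow\ y=x^*\text{ on }[-L,L],\quad|t-t_0|<1/L.\tag{9}$$
Let $W=x^*_{[-L',L']}$, where $L'\ge L$ is so large that $x_{[-L',L']}=W$ implies $\operatorname{dist}(\Pi(x,t_0),\Pi(x^*,t_0))<\varepsilon_0$. By Gronwall's inequality, choose $C_1$ so that points of $\Lambda$ at distance less than $e^{-C_1k}$ stay $\varepsilon_0$-close for times $|s|\le k\max\tau$.

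Now take $x,y,t$ as in the statement. The hypotheses are open in $x$, and the conclusion involves finitely many of its symbols. So we may assume $x\in\Sigma_0$.

Let $s_\pm$ be the flow times from $(x,t_0)$ to $(\sigma^{k_\pm}x,t_0)$. Write $(y,t+s_\pm)=(\sigma^{l_\pm}y,t_\pm)$, where $l_-\le0\le l_+$ and $0\le t_\pm<\tau(\sigma^{l_\pm}y)$. By (9), $\sigma^{l_\pm}y$ and $\sigma^{k_\pm}x$ agree on $[-L,L]$, and $t_\pm=t_0+o(1)$.

Define $\bar y\in\Sigma$ by
$$\bar y=y\text{ on }[l_-,l_+],\qquad\bar y_{l_++j}=x_{k_++j},\qquad\bar y_{l_--j}=x_{k_--j}\quad(j\ge0).$$
On each of the three pieces, $\bar y$ agrees with the sequence it copies for $L$ further symbols beyond the junctions. By Hölder continuity, corresponding sums of $\tau$ differ by a geometric series of size $o(1)$, and corresponding images under $\pi$ are $o(1)$-close. Hence
$$\sup_{s\in\mathbb R}\operatorname{dist}(\Pi(\bar y,t+s),\Pi(x,t_0+s))=o(1).$$

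For large $L$, expansivity of the flow gives $\Pi(\bar y,t)=\Pi(x,t_0+s_0)$ with $|s_0|<t_0/2$. Since $x\in\Sigma_0$, these are the same point of $\Sigma^\tau$. Since $0\le t<\tau(\bar y)+o(1)$, it follows that $\bar y=x$ and $t=t_0+s_0$.

The times at which the orbit of $x$ reaches the indices $l_\pm$ and $k_\pm$ now differ by at most $t_0/2+o(1)<\min\tau$. Thus $l_\pm=k_\pm$, which proves the lemma. ∎

### 4.2 The random perturbation

Fix $\chi\in C_c^\infty((-3,3))$ with $\chi\ge0$ and $\chi=1$ on $[-2,2]$. For large $\ell$, put $\varrho=e^{-3C_1\ell}$. Let $\mathcal T_\ell$ consist of the functions
$$\phi(z)=(z_\alpha-y_\alpha)\prod_{\beta=1}^{\dim M}\chi\Big(\frac{z_\beta-y_\beta}{\varrho}\Big).$$
Here $z$ is one of our charts, $\alpha<\dim M$, and $y\in\varrho\mathbb Z^{\dim M}$ is such that the cube of half-side $t_0$ about $y$ lies in the chart.

We have $\#\mathcal T_\ell\le e^{C\ell}$, and $\|\phi\|_{C^k}\le e^{C_k\ell}$ for each finite $k\le r$. Define
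$$\Gamma=\sum_{\ell\ge\ell_0}e^{-\ell^2}\sum_{\phi\in\mathcal T_\ell}\zeta_{\ell,\phi}\,\phi ,$$
where the $\zeta_{\ell,\phi}$ are independent and have a common $C^\infty$ density supported in $[-1,1]$. The series converges in $C^r$, uniformly in the coefficients. So its law has compact support in $\mathcal C$. For $d>1$ use independent copies in the $d$ coordinates.

### 4.3 Most samples contain an isolated word

Fix $p\ge1$. Let $m=4\ell^2$ and $2m\le n\le\ell^3$. A *sample* consists of $4p$ admissible words $u_i,u_i',v_i,v_i'$ $(1\le i\le p)$ of length $2n$, indexed as in Section 3. Its *corners* are the $4p$ labelled concatenations
$$u_iv_i,\quad u_i'v_i,\quad u_iv_i',\quad u_i'v_i',$$
with signs $+,-,-,+$.

Cut $[m,2m)$ into $\ell$ blocks of length $4\ell$. A block of $v_i$ is *framed* if its first and last quarters both contain $W$. Its *core* is its middle half.

Call the sample *separated* if, for some $i$, both of the following hold.

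- **(a)** The word $u_i$ contains $W$ inside $[-2m,-m)$ and differs from $u_i'$ somewhere in $[-m,0)$.
- **(b)** Some framed block of $v_i$ has a core word that occurs only twice among all the corners, namely at its own position in $u_iv_i$ and in $u_i'v_i$.

**Lemma 4.** Let the words be independent with law $\mu_{f'}$, where $f'\in\mathcal N_j$. There is $c_j>0$, independent of $p$ and $f'$, such that for $\ell\ge\ell_1(p,j)$ the sample fails to be separated with probability at most $e^{-c_jp\ell^2}$.

*Proof.* List the $4p$ words and reveal their symbols in order. By mixing, there is $L$ such that every symbol has at least two continuations of length $L$, one of which contains $W$. Each continuation has conditional probability at least $j^{-L}$.

Hence there is $h=h(j)>0$ such that, for large $t$, each of the following has conditional probability at most $e^{-ht}$:

- the next $t$ symbols of a word spell a prescribed word;
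- the next $t$ symbols of a word contain no copy of $W$.

Call $i$ *good* if (a) holds and at least $\ell/2$ blocks of $v_i$ are framed. An index is bad with probability at most
$$2e^{-hm}+2^\ell(2e^{-h\ell})^{\ell/2}\le e^{-h\ell^2/3}.$$
By independence, at least $p/2$ indices are good outside an event of probability at most $2^pe^{-hp\ell^2/6}$.

Suppose that at least $p/2$ indices are good but the sample is not separated. Then there are at least $p\ell/4$ disjoint cores, each with an additional occurrence.

By a *segment* we mean $\ell$ consecutive positions in one of the $4p$ words. An additional occurrence has length $2\ell$, so it contains a grid interval $[t\ell,(t+1)\ell)$. A grid interval does not cross the junction of a corner, so it defines a segment $J'$. Let $J$ be the corresponding segment of the core. Then $J\ne J'$, and they spell the same word. The segments $J$ are pairwise disjoint. Any two of the segments $J'$ are equal or disjoint.

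Call a segment *old* if a segment starting earlier in the list spells the same word. If $J$ is not old, then $J'$ is old. Moreover, those $J$ that are not old spell distinct words, so their partners $J'$ are distinct. Whether or not half of the $J$ are old, we therefore obtain at least $N=\lceil p\ell/8\rceil$ pairwise disjoint old segments.

Fix a segment and condition on all preceding symbols. If it is old, its word is determined by the starting position of an earlier copy. This remains true when the two overlap, by copying one symbol at a time. So it is old with conditional probability at most $8pn\,e^{-h\ell}$.

Summing over the positions of $N$ disjoint segments bounds the probability of the remaining event by
$$\big((8pn)^2e^{-h\ell}\big)^N\le e^{-hp\ell^2/16}$$
for large $\ell$, because $n\le\ell^3$. Take $c_j=h/20$. ∎

### 4.4 A test function detects the isolated word

If all corners of a sample are admissible, define
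$$\lambda(\phi)=\sum_{\text{corners }uv}\pm\sum_{t=-n}^{n-1}g_\phi(\sigma^tx_{uv}).$$

**Lemma 5.** If the sample is also separated and $\ell$ is large, then some $\phi\in\mathcal T_\ell$ satisfies $|\lambda(\phi)|\ge e^{-17C_1\ell^2}$.

*Proof.* Let $[j-2\ell,j+2\ell)$ be the block in (b). Put
$$x=\sigma^jx_{u_iv_i},\quad x'=\sigma^jx_{u_i'v_i},\quad P=\Pi(x,t_0),\quad P'=\Pi(x',t_0).$$
The sequences $x,x'$ agree on $[-m,m]$. So $\operatorname{dist}(P,P')\le Ce^{-cm}=o(\varrho)$.

Choose a chart for $P$ and a lattice point $y$ with $|y-z(P)|_\infty\le\varrho$. Consider the functions $\phi\in\mathcal T_\ell$ with centre $y$. Their supports lie within distance $C\varrho<e^{-2C_1\ell}$ of $P$.

Suppose one of the orbit pieces defining $\lambda$ meets this support. Apply Lemma 3 with the two framing copies of $W$ and $k=2\ell$. It shows that the core word occurs at the corresponding position of that corner, and that the meeting time lies in $(t_0/2,3t_0/2)$. By (b), only the arcs through $P$ and $P'$ contribute. Therefore
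$$\lambda(\phi)=\int_{-t_0/2}^{t_0/2}\big[\phi(\varphi_sP)-\phi(\varphi_sP')\big]ds=\varrho\Big(\int\chi\Big)\big(z_\alpha(P)-z_\alpha(P')\big).$$

Let $\Delta=\max_{\alpha<\dim M}|z_\alpha(P)-z_\alpha(P')|$. Some point $\Pi(x',t)$ with $|t-t_0|\le\varrho$ lies within $C\Delta$ of $P$.

Apply Lemma 3 again with $k=4m$, now using the copy of $W$ from (a) on the left. By (a), $x$ and $x'$ differ between the two copies. Hence $C\Delta\ge e^{-4C_1m}=e^{-16C_1\ell^2}$. Choosing $\alpha$ to attain the maximum proves the lemma. ∎

### 4.5 Proof of Theorem A

Fix $G_0\in\mathcal C^d$ and put $G=G_0+\Gamma$. Fix integers $A,j,D$ and $f'\in\mathcal N_j'$. Set
$$\varepsilon_1=\min\Big\{\frac18,\frac1{2A(17C_1+1)}\Big\},\qquad\ell=\lfloor\sqrt{\varepsilon_1k}\rfloor,\qquad n=Dk.$$
Then $2m\le n\le\ell^3$ for large $k$.

Let $(b,w)$ lie in the region in (6). Some coordinate of $w$, say $w_1$, satisfies $|w_1|\ge ce^{k/A}$.

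Expand the $p$-th power of $Q=Q_n^{\mu_{f'}}(w\cdot g-b\tau)\ge0$ as an average over samples. A sample with an inadmissible corner contributes zero. Every other sample contributes $e^{iw\cdot\lambda(\Gamma)}$ times a unimodular factor independent of $\Gamma$.

For a separated sample, take $\phi$ from Lemma 5 and integrate first in the coefficient $\zeta_{\ell,\phi}$ of $\Gamma_1$. This gives the Fourier transform of a smooth compactly supported density at a point of modulus
$$|w_1|e^{-\ell^2}|\lambda(\phi)|\ge ce^{k/(2A)}.$$
That transform is $O(e^{-Nk})$ for every $N$. Lemma 4 bounds the contribution of the remaining samples.

Thus there is a rational $\kappa=\kappa(A,j)\in(0,1)$, **independent of $p$**, such that for every $p$ and all large $k$,
$$\mathbb E_\Gamma Q^p\le C_pe^{-3\kappa pk},\qquad\text{and hence}\qquad\mathbb P(Q>e^{-2\kappa k})\le C_pe^{-\kappa pk}.$$

The region in (6) has an $e^{-2k}$-net with $O(e^{3(d+1)k})$ points. Choose $p>3(d+1)/\kappa$. By Borel–Cantelli, almost surely $Q\le e^{-2\kappa k}$ on the net for all large $k$. Since $Q$ is $O(k)$-Lipschitz in $(b,w)$, (6) follows.

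There are only countably many choices of $A,j,D,f'$. So $G_0+\Gamma\in\mathcal G_d$ almost surely. Proposition 2 completes the proof. ∎

## 5. Large deviations and mixing

From now on $G\in\mathcal G_1$, and $\theta$ is close enough to $1$ that all the Hölder functions involved have finite norm.

### 5.1 Three tools

**Lemma 6.** In the setting of (7), let $k\ge1$ be an integer with $|kw|\ge R_0$ and $|kb|\le|kw|^A$. Then
$$\|\mathcal L_\psi^n\|_{\theta,R}\le C\exp\Big(-\frac{cn}{k^2\log(2kR)}\Big).$$

*Proof.* Use the uniformly equivalent norm $\max\{\|h\|_\infty,|h|_\theta/(2C_0R)\}$, and let $h$ have norm at most $1$. Then $|h^k|_\theta\le2C_0kR$. By (7), for $N=\lceil C\log(2kR)\rceil$ with $C$ large,
$$\|\mathcal L^N_{k\psi}(h^k)\|_\infty\le\tfrac12.$$

At a given point, $\mathcal L_\psi^Nh=\mathbb EY$ and $\mathcal L_{k\psi}^N(h^k)=\mathbb EY^k$ for a random variable with $|Y|\le1$. Write $\mathbb EY=(1-t)\zeta$ with $|\zeta|=1$ and $0\le t\le1$. Then $\mathbb E|Y-\zeta|^2\le2t$, so
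$$\tfrac12\le\mathbb E|Y^k-\zeta^k|\le k\sqrt{2t}.$$
Thus $t\ge1/(8k^2)$.

Also, (2) gives $|\mathcal L_\psi^Nh|_\theta/(2C_0R)\le\theta^N+\frac12\le\frac78$. Hence $\mathcal L_\psi^N$ has norm at most $1-1/(8k^2)$. Now iterate. ∎

In particular, on any fixed line $b=aw$ and for any $w_0>0$,
$$\|\mathcal L_\psi^n\|_{\theta,R}\le CRe^{-cn}\qquad(|w|\ge w_0).\tag{10}$$
Indeed, use (7) with $A=2$ for large $|w|$, and Lemma 6 with a fixed $k$ otherwise.

The next lemma handles dependence on stable coordinates.

**Lemma 7.** Let $\Pr(f)=0$. Let $\Phi$ be a complex linear combination of $g$ and $\tau$, with the real parts of the coefficients in a bounded set and $\operatorname{Im}\Phi=\psi$. Put $P_1=\Pr(f+\operatorname{Re}\Phi)$, and normalize $\mathcal L_\psi$ with respect to $f+\operatorname{Re}\Phi$. For $B_1,B_2$ on $\Sigma$ with $\|B_i\|_\theta\le1$, set
$$I_n=\int B_1\,e^{S_n\Phi}\,B_2\circ\sigma^n\,d\mu_f.$$

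(i) We have $|I_n|\le CR^2e^{nP_1}\big(\theta^{n/2}+\|\mathcal L_\psi^{\lceil n/2\rceil}\|_{\theta,R}\big)$.

(ii) For coefficients in a small complex neighbourhood of any real point,
$$I_n=e^{n\Pr(f+\Phi)}\big(c_\Phi(B_1,B_2)+O(\eta^n)\big),\qquad\eta<1.$$
Here $e^{\Pr(f+\Phi)}$ is the perturbed leading eigenvalue, and $c_\Phi$ is a bounded bilinear form depending holomorphically on $\Phi$. For real $\Phi$, $c_\Phi(1,1)>0$.

*Proof.* Absorb $e^{U\Phi}$ into $B_1$ and $e^{-U\Phi}$ into $B_2$. Each norm grows by at most a factor $CR$, and we may now assume $\Phi=\Phi^+$.

Let $B^{(l)}$ be obtained from $B$ by replacing the coordinates before $-l$ by a fixed past depending on $x_{-l}$. Then $\|B-B^{(l)}\|_\infty\le\theta^l|B|_\theta$.

The conditional expectation of $B_1$ given $(x_j)_{j\ge0}$ is
$$\bar B_1=\lim_{l\to\infty}L_{\tilde f}^l(B_1^{(l)}\circ\sigma^l).$$
For two futures with a common prefix of length $k\ge1$, corresponding weights in this expression have ratio $1+O(\theta^k)$. Corresponding values of $B_1$ differ by at most $\theta^k|B_1|_\theta$. So $\|\bar B_1\|_\theta\le C\|B_1\|_\theta$.

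By (4), $\int e^{S_n\operatorname{Re}\Phi}d\mu_f\asymp e^{nP_1}$. Taking $l=\lfloor n/2\rfloor$ and replacing $B_2$ by $B_2^{(l)}$ therefore gives
$$I_n=\int\big(L_{\tilde f+\Phi}^{n-l}\bar B_1\big)\,e^{S_l\Phi}\,B_2^{(l)}\circ\sigma^l\,d\mu_f+O(R^2\theta^le^{nP_1}).$$
This proves (i).

For (ii), analytic perturbation theory gives $L^k_{\tilde f+\Phi}=\lambda^k(\mathsf P+O(\eta_1^k))$. Here $\lambda=e^{\Pr(f+\Phi)}$, $\eta_1<1$, and $\mathsf P$ is the eigenprojection. Put
$$c_l=\lambda^{-l}\int(\mathsf P\bar B_1)\,e^{S_l\Phi}\,B_2^{(l)}\circ\sigma^l\,d\mu_f.$$
Since $\mathsf P\bar B_1$ is an eigenfunction, $|c_{l+1}-c_l|\le C(\theta e^{P_1}/|\lambda|)^l$.

On a small neighbourhood, $e^{P_1}/|\lambda|$ is as close to $1$ as we wish. So $\lambda^{-n}I_n$ converges uniformly and exponentially fast, and its limit is holomorphic. Positivity follows from $I_n\asymp e^{nP_1}$ when $\Phi$ is real and $B_1=B_2=1$. ∎

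The third tool is a smoothing inequality. For a finite positive measure $\mathsf M$ on $\mathbb R$ and $V>0$, put
$$\widehat{\mathsf M}(w)=\int e^{iwy}d\mathsf M(y),\qquad\mathfrak p(y)=\frac1{2\pi}\int_{-V}^V\widehat{\mathsf M}(w)e^{-iwy}dw.$$
Then, for intervals $I\subset[-1,1]$,
$$\Big|\int_Ie^{-\xi y}d\mathsf M-\int_Ie^{-\xi y}\mathfrak p(y)\,dy\Big|\le\frac{C_\xi}V\int_{-V}^V|\widehat{\mathsf M}|.\tag{11}$$

To see this, use Selberg's functions $s_-\le1_I\le s_+$ [V]. They have Fourier transforms supported in $[-V,V]$ and satisfy $\|s_\pm-1_I\|_{L^1}=2\pi/V$. Since $\int s_\pm\,d\mathsf M=\int s_\pm\mathfrak p$, we get (11) for $\xi=0$. The general case follows by writing the monotone weight as an integral of indicators of subintervals.

### 5.2 Proof of Theorem B(i)

Put $g_a=g-a\tau$. Since $a$ is interior, $g_a$ has invariant averages of both signs. So $\Pr(f+tg_a)\to\infty$ as $|t|\to\infty$, and $g_a$ is not cohomologous to a constant. Thus $\xi$ exists and $\omega>0$.

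Let $\mathsf M(dy)=e^{-nJ+\xi y}\mu_f\{S_ng_a\in dy\}$. Then
$$\widehat{\mathsf M}(w)=e^{-nJ}\int e^{(\xi+iw)S_ng_a}d\mu_f.$$
Fix a small $w_0>0$. For $|w|\ge w_0$, Lemma 7(i) and (10) give $|\widehat{\mathsf M}(w)|\le C(1+|w|)^3e^{-cn}$. Take $\delta=c/9$ and $V=e^{2\delta n}$. The integral of $|\widehat{\mathsf M}|$ over $w_0\le|w|\le V$ is then exponentially small.

For $|w|\le w_0$, Lemma 7(ii) gives
$$\widehat{\mathsf M}(w)=K(w)\exp\big(n(-\tfrac12\omega w^2+c_3w^3+O(w^4))\big)+O(\eta^n),$$
where $K(w)$ is analytic and $K=K(0)>0$. Substitute $w=t/\sqrt n$ in the integral defining $\mathfrak p$. The corrections of relative order $n^{-1/2}$ are odd in $t$ and integrate to zero. So, uniformly for $|y|\le1$,
$$\mathfrak p(y)=\frac K{\sqrt{2\pi\omega n}}\big(1+O(1/n)\big).$$
The error in (11) is $O(e^{-2\delta n})=O(e^{-\delta n}|I|)$. ∎

### 5.3 Proof of Theorem B(ii)

Put $E=\xi'(G-a)-\gamma$, so that $\Pr(f+g_E)=0$. Let $\mathsf M(dy)=e^{-\gamma T+\xi'y}m_F\{Y_T\in dy\}$. Then $|\widehat{\mathsf M}(w)|=|Z(T)|$, where
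$$Z(T)=\int\exp\Big(\int_0^T(E+iwG)\circ\varphi_t\,dt\Big)dm_F.$$
Write $Z=\sum_nZ_n$, according to the number $n$ of times the suspension orbit crosses the base. For large $T$, only $n\asymp T$ contribute.

At $w=0$, (4) gives $Z_n(T)\le C\mu_{f+g_E}\{|S_n\tau-T|\le C\}$. Each point belongs to boundedly many of these sets. Hence $\mathsf M(\mathbb R)=O(1)$.

For $n\ge1$, extend $Z_n$ by zero to $T<0$. It is continuous and compactly supported. Parametrize an orbit by its endpoints $(x,t)$ and $(\sigma^nx,t')$, so that $T=S_n\tau(x)+t'-t$. This gives
$$\int Z_n(T)e^{-ibT}dT=\frac{I_n}{\int\tau\,d\mu_f},$$
where $\Phi=g_E+i(wg-b\tau)$ and
$$B_{1,2}(x)=\int_0^{\tau(x)}\exp\Big(\mp\int_0^t(E+iwG-ib)(\Pi(x,s))\,ds\Big)dt.$$

We have $\|B_i\|_\theta\le CR$. Integration by parts gives $\|B_i\|_\infty\le C(1+|w|)/|b|$. So $|I_n|\le C(1+|w|)^2/b^2$, and Fourier inversion in $b$ applies. For $|w|\ge T^{-1/3}$, split the resulting expression for $Z(T)$ as follows.

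- The range $|b|>(T+|w|)^{10}$ contributes $O((T+|w|)^{-7})$.
- If $|w|\ge T$, the remaining range has $|b|\le|w|^{11}$. By (7) and Lemma 7(i), it contributes $O(|w|^Ce^{-cT})$.
- If $T^{-1/3}\le|w|\le T$, take $k=\lceil T^{2/5}\rceil$. In the remaining range, $|kw|\ge T^{1/15}$ and $|kb|\le T^{11}$. Lemma 6 with $A=165$ and Lemma 7(i) bound its contribution by $O(T^Ce^{-cT^{1/5}/\log T})$.

For small $\delta$ and $V=e^{2\delta T}$, it follows that
$$\int_{T^{-1/3}\le|w|\le V}|\widehat{\mathsf M}(w)|\,dw=O(T^{-6}).$$
Therefore, for $|y|\le1$,
$$|\mathfrak p(y)-\mathfrak p(0)|\le C\int_{|w|\le T^{-1/3}}|w|\,dw+O(T^{-6})=O(T^{-2/3}).$$
Now apply (11) and set $K_T=\mathfrak p(0)$. ∎

**Remark.** If the flow is weak mixing, every $G\in\mathcal G_1$ is flow independent. Indeed, suppose $\alpha\tau+\beta g$ has integer periodic sums. Applying (1) to large multiples forces $\beta=0$, and weak mixing then forces $\alpha=0$.

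For transitive Anosov flows and flow independent Hölder $G$, Waddington [W, Theorem 1] proves that $\sqrt T\,e^{-\gamma T}m_F\{Y_T\in[0,1]\}$ has a positive limit. So on every weak mixing transitive Anosov flow, Theorem B(ii) gives, for some $K'>0$,
$$m_F\{|Y_T|<e^{-\delta T}\}\sim 2K'\,T^{-1/2}e^{(\gamma-\delta)T}.$$

### 5.4 Proof of Theorem C

The flow $\varphi^H_t$ of $X/H$ is coded by the same $\Sigma$ and $\pi$, with roof $g=g_H$. A Hölder equilibrium state $m$ is the normalized image of $\mu_f\times dt$ for some Hölder $f$ with $\Pr(f)=0$.

For Hölder $u,v$, put $\mathsf c(T)=\int u\cdot v\circ\varphi_T^H\,dm$. Decomposing as in Section 5.3, for $\operatorname{Re}z>0$,
$$\int_0^\infty e^{-zT}\mathsf c(T)\,dT=\mathsf e(z)+\frac1{\int g\,d\mu_f}\sum_{n\ge1}I_n.$$
The term $\mathsf e$ comes from orbits with no crossing; it is entire and bounded on vertical strips. In $I_n$ we have $\Phi=-zg$ and
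$$B_1(x)=\int_0^{g(x)}e^{zt}u(\varphi_t^H\pi x)\,dt,\qquad B_2(x)=\int_0^{g(x)}e^{-zt}v(\varphi_t^H\pi x)\,dt.$$

Near $z=0$, Lemma 7(ii) continues the sum meromorphically, with denominator $1-e^{\Pr(f-zg)}$. This denominator has a simple zero at $0$, because $\int g\,d\mu_f>0$.

For $|\operatorname{Im}z|\ge w_0$ and $|\operatorname{Re}z|\le\varepsilon$, with $\varepsilon$ small, Lemma 7(i) and (10) on the line $b=0$ give $|I_n|\le C(1+|z|)^5e^{-cn}$. So the Laplace transform extends to $\operatorname{Re}z\ge-\varepsilon$ with growth $O(|z|^5)$, and its only possible singularity is a simple pole at $0$.

Convolve $\mathsf c\,1_{[0,\infty)}$ with a centred Gaussian of variance $\varsigma^2\le1$. This multiplies the transform by $e^{\varsigma^2z^2/2}$. Moving the inversion contour to $\operatorname{Re}z=-\varepsilon$ shows that the convolution at $T$ equals
$$c_\infty+O(\varsigma^{-6}e^{-\varepsilon T}),$$
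where the residue $c_\infty$ does not depend on $\varsigma$.

The function $\mathsf c$ is bounded and uniformly Hölder. Taking $\varsigma=e^{-\varepsilon T/7}$ therefore gives $\mathsf c(T)=c_\infty+O(e^{-c'T})$. By ergodicity, $c_\infty=\int u\,dm\int v\,dm$.

Finally, an Axiom A flow on a compact manifold has finitely many basic sets. The intersection of the corresponding prevalent subsets of $C^r(M)$ is dense. It therefore contains functions $H$ arbitrarily $C^r$-close to $1$, and $X/H$ is the required approximation. ∎
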